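\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}

\title[Phase transitions for the Yamabe problem]{Phase transitions for the Yamabe problem on homogeneous spheres and projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
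We decide, for each family of homogeneous metrics on a simply connected compact rank one symmetric space, whether stability for the Yamabe functional implies global minimality. A homogeneous metric on $\Sph^7$ or $\CP^3$, or a $\mathrm{Spin}(9)$-invariant metric on $\Sph^{15}$, is a Yamabe minimizer if and only if
\[
\lambda_1\ge \frac{R}{N-1},
\]
where $N$ is the dimension and $R$ the scalar curvature. As the Hopf fibers shrink, the minimizers leave the homogeneous branch continuously. On $\Sph^{4k+3}$ and $\CP^{2k+1}$ with $k\ge2$, minimality fails strictly before stability does, and the minimizers jump. The proof combines a L\'evy--Gromov inequality for homogeneous Ricci flows, a sharp critical Sobolev inequality on Riemannian submersions, and a cubic obstruction.
\end{abstract}

\maketitle

\section{Introduction}

The Yamabe problem asks for a metric of least normalized total scalar curvature in a given conformal class. Such a metric always exists and has constant scalar curvature, by the work of Yamabe, Trudinger, Aubin and Schoen; see \cite{LP}. It is much harder to recognize one. A conformal class may contain many metrics of constant positive scalar curvature, and there is no general test for minimality. This paper treats the homogeneous metrics on spheres and projective spaces.

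All manifolds are closed and connected. Integrals over a manifold and $L^r$ norms refer to the volume measure $\mu$ normalized to have mass one. Let $(M,g)$ have dimension $N\ge3$ and constant scalar curvature $R$, and put
\begin{equation}\label{eq:Q}
Q_g(u):=\frac{1}{\|u\|_p^2}\int_M\Big(\frac{4(N-1)}{N-2}|\nabla u|^2+Ru^2\Big),\qquad p:=\frac{2N}{N-2}.
\end{equation}
We call $g$ a \emph{Yamabe metric} if the constants minimize $Q_g$. We call $g$ \emph{stable} if the second variation at the constants is nonnegative, which means that the first positive Laplace eigenvalue satisfies
\begin{equation}\label{eq:stable}
\lambda_1(g)\ge\frac{R}{N-1}.
\end{equation}
Every Yamabe metric is stable. The question is when the converse holds.

By Ziller's classification \cite{Ziller}, a homogeneous metric on a simply connected compact rank one symmetric space is either symmetric or isometric to an invariant metric on one of the following Hopf fibrations $F^m\to M^N\to B^n$:
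\begin{equation}\label{eq:list}
\begin{array}{llll}
\mathrm{(A)}&\Sph^1\to\Sph^{2k+1}\to\CP^k,&\mathrm U(k+1),&k\ge1,\\
\mathrm{(B)}&\Sph^3\to\Sph^{4k+3}\to\HP^k,&\mathrm{Sp}(k+1),&k\ge0,\\
\mathrm{(C)}&\Sph^2\to\CP^{2k+1}\to\HP^k,&\mathrm{Sp}(k+1),&k\ge1,\\
\mathrm{(D)}&\Sph^7\to\Sph^{15}\to\Sph^8,&\mathrm{Spin}(9).&
\end{array}
\end{equation}
Start from the unit round metric, or in (C) from the Fubini--Study metric with curvature in $[1,4]$. The invariant metrics are obtained by multiplying its horizontal part by $h>0$ and its vertical part by $x>0$. In (B) the vertical part may be any left-invariant metric on $\Sph^3$, with eigenvalues $x_1\le x_2\le x_3$. The fibers are totally geodesic and the base is Einstein.

We write $g_x$ for the \emph{canonical variation}, in which $h=1$ and all vertical eigenvalues equal $x$. Its two thresholds are
\begin{equation}
x_\#:=\inf\{x: g_x\text{ is stable}\},\qquad x_c:=\inf\{x:g_x\text{ is Yamabe}\}.
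\end{equation}
Suppose $x_c>0$. Borrowing the language of mean-field theory \cite{CP}, we call the transition \emph{continuous} if the positive minimizers of $Q_{g_x}$ with $\|u\|_p=1$ tend to $1$ in $H^1$ as $x\uparrow x_c$, and \emph{discontinuous} if they do not.

The local theory of these metrics is well understood. Bettiol and Piccione found the bifurcation instants of the canonical variations on spheres \cite{BP}, and Otoba and Petean treated more general submersions \cite{OP}. Bettiol, Lauret and Piccione computed $\lambda_1$ for all the metrics in \eqref{eq:list} and classified the stable ones \cite{BLP}. Less is known about global minimality. Einstein metrics are Yamabe by Obata's theorem \cite{Obata}. B\"ohm, Wang and Ziller extended this to constant scalar curvature metrics in an unquantified neighborhood of a non-round Einstein metric \cite{BWZ}; see also \cite{LPZ}. Kato's comparison criterion covers sufficiently long fibers \cite{Kato}. LeBrun showed that, among the strictly stable invariant metrics on a homogeneous space, the Yamabe metrics form a closed set and those that are unique minimizers form an open set \cite{LeBrun}. These results leave open whether minimality persists up to the first bifurcation, as it does on $\Sph^1\times\Sph^{N-1}$ by work of Kobayashi and Schoen \cite{Kob87,Schoen}.

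The answer depends on the base of the fibration.

\begin{thm}[Main result]\label{thm:main}
Let $g$ be an invariant metric on one of the spaces \eqref{eq:list}, scaled so that $h=1$.
\begin{enumerate}
\item Suppose that the base is $\Sph^n$ with $n\in\{4,8\}$; that is, we are in case \textup{(B)} or \textup{(C)} with $k=1$, or in case \textup{(D)}. Then
\begin{equation}\label{eq:main}
g\text{ is Yamabe}\iff g\text{ is stable}\iff R\le 4n(N-1).
\end{equation}
In particular $x_c=x_\#$. The transition is continuous.
\item In cases \textup{(B)} and \textup{(C)} with $k\ge2$, the metric $g_x$ is stable exactly for $x\ge x_\#$ and Yamabe exactly for $x\ge x_c$, and
\begin{equation}
x_\#<x_c<x_0 .
\end{equation}
Here $x_\#$ and $x_0$ are determined by
\begin{equation}\label{eq:x0}
\frac{R(g_{x_\#})}{N-1}=8(k+1),\qquad \frac{R(g_{x_0})}{N-1}=\frac{16k(k+2)}{4k-1}.
\end{equation}
At $x_c$ there are both constant and nonconstant minimizers, and the transition is discontinuous.
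\item In case \textup{(A)}, and in case \textup{(B)} with $k=0$, there is no transition: $g$ is always Yamabe.
\end{enumerate}
In \textup{(1)} and \textup{(3)}, if $g$ is Yamabe and not round, then the constants are the only minimizers of $Q_g$.
\end{thm}

The substance of the theorem lies in (1) and (2). Part (3) comes out of the same argument and completes the list. For $\Sph^7$, part (1) covers the whole three-parameter family. Along the canonical variations, the exact thresholds compare as follows with the parameter $x_E$ of the second Einstein metric:
\begin{equation}
\begin{array}{c|ccc}
M&\Sph^7&\CP^3&\Sph^{15}\\ \hline
x_E&1/5&1/2&3/11\\
x_c=x_\#&(3\sqrt2-4)/2&\sqrt5-2&(\sqrt{19}-4)/2
\end{array}
\end{equation}

\begin{remark}[The discontinuous threshold]
Part (2) shows that the two sets considered in \cite{LeBrun} can differ. We do not have a formula for $x_c$ in this regime. On $\Sph^{11}$, for example, the theorem gives $0.052<x_c<0.105$.
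\end{remark}

The proof rests on two sharp inequalities. The first, Theorem~\ref{thm:LG}, concerns a Ricci flow of constant scalar curvature metrics that shrinks to a point. Its isoperimetric profile dominates that of the round sphere with the same extinction time. Thus a left-invariant metric on $\Sph^3$ with $R\ge6$ satisfies the L\'evy--Gromov inequality of the unit sphere, even if its Ricci curvature is not positive.

The second, Theorem~\ref{thm:sobolev}, is a critical Sobolev inequality on a fibration whose base and fiber satisfy L\'evy--Gromov inequalities. When the base is round, it says that the metrics at the stability threshold are Yamabe. Obata's identity then carries minimality backward along the Ricci flow. When the base is $\HP^k$ with $k\ge2$, a first eigenfunction has nonzero third moment, and this lowers $Q_g$ at the threshold.

Section~\ref{sec:var} collects the general variational facts. Sections~\ref{sec:iso} and~\ref{sec:sob} prove the two inequalities, and Section~\ref{sec:hopf} applies them to the Hopf fibrations. Section~\ref{sec:cubic} contains the cubic obstruction, and Section~\ref{sec:proof} concludes.

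\section{Variational formulation}\label{sec:var}

In this section all metrics have constant scalar curvature and $N\ge3$. We use the following standard facts \cite{LP,Besse}. The functional $Q_g$ has a minimizer, and minimizers are smooth and do not vanish. The Yamabe constant $Y(g)=\Vol(g)^{2/N}\min Q_g$ is continuous in $g$, and $Y(g)<Y(\Sph^N)$ unless $g$ is conformal to the round sphere. If $g$ is Einstein and not the round sphere, the constants are the only minimizers. A constant scalar curvature metric conformal to the round sphere is round \cite{Obata}.

For a smooth function $\psi$ of mean zero, Taylor expansion gives
\begin{equation}\label{eq:taylor}
Q_g(1+\ep\psi)=R+\frac{4\ep^2}{N-2}\int\big((N-1)|\nabla\psi|^2-R\psi^2\big)-\frac{(p-1)(p-2)}3R\,\ep^3\int\psi^3+O(\ep^4).
\end{equation}

\begin{lemma}[Limits of minimizers]\label{lem:compact}
Let $g_i\to g$ smoothly, with the same normalized measure. Suppose that $g$ has $R>0$ and is not conformal to the round sphere. Let $u_i>0$ minimize $Q_{g_i}$, with $\|u_i\|_p=1$. Then a subsequence converges in $H^1$ to a minimizer of $Q_g$. If \eqref{eq:stable} is strict for $g$ and no $g_i$ is Yamabe, the limit is nonconstant.
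\end{lemma}

\begin{proof}
The $u_i$ are bounded in $H^1$ and form a minimizing sequence for $Q_g$. Since $Y(g)<Y(\Sph^N)$, normalized minimizing sequences are precompact in $H^1$ \cite{Lions}. If \eqref{eq:stable} is strict, then by \eqref{eq:taylor} the Hessians of $Q_{g_i}$ at $1$ are uniformly coercive on functions of mean zero for large $i$. These functionals are scale invariant, and they converge to $Q_g$ in $C^2$ near $1\in H^1$. Hence $Q_{g_i}\ge Q_{g_i}(1)$ on a fixed neighborhood of $1$. If $g_i$ is not Yamabe, $u_i$ lies outside that neighborhood.
\end{proof}

Suppose now that $\partial_tg=-2\Ric$ and that every $g(t)$ has constant scalar curvature. Then $\mu$ does not depend on $t$, and
\begin{equation}\label{eq:Rdot}
\Vol'=-R\Vol,\qquad R'=2|\Ric|^2\ge\frac2NR^2 .
\end{equation}
In particular the trace-free Ricci tensor $E$ has spatially constant norm. The next lemma combines the first variation of the Yamabe constant along the flow \cite{ChangLu} with Obata's identity \cite{Obata}.

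\begin{lemma}[Backward propagation]\label{lem:back}
Let $g(t)$, $0\le t\le t_1$, be such a flow, and suppose that $g(t_1)$ is Yamabe. Then for $t<t_1$ the metric $g(t)$ is Yamabe, and the constants are its only minimizers unless it is the round sphere.
\end{lemma}

\begin{proof}
Put $D_u(t)=\Vol^{2/N}(R-Q_{g(t)}(u))$ and $D=\max_uD_u\ge0$. Fix $t$, and let $u=\phi^{-(N-2)/2}$ be a minimizer at that time, with $\int\phi^{-N}=1$. Define
\[
\Theta=\phi E+(N-2)\Big(\nabla^2\phi-\frac{\Delta\phi}Ng\Big).
\]
Using \eqref{eq:Rdot} and $\dv E=0$, we find
\begin{align*}
\frac{D_u'(t)}{2\Vol^{2/N}}
&=|E|^2-(N-1)(N-2)\int\phi^{-N}E(\nabla\phi,\nabla\phi)-|E|^2\int\phi^{2-N}\\
&=|E|^2-\int\phi^{1-N}\langle E,\Theta\rangle .
\end{align*}
The metric $\phi^{-2}g$ has constant scalar curvature and trace-free Ricci tensor $\Theta/\phi$. Its contracted Bianchi identity reads $\dv_g(\phi^{1-N}\Theta)=0$. Pairing with $\nabla\phi$ gives
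\[
\int\phi^{1-N}|\Theta|^2=\int\phi^{2-N}\langle E,\Theta\rangle,
\qquad\text{hence}\qquad
\int\phi^{1-N}|\Theta|^2\le|E|^2\int\phi^{3-N}.
\]
By the Cauchy--Schwarz and H\"older inequalities,
\[
\int\phi^{1-N}\langle E,\Theta\rangle\le|E|^2\Big(\int\phi^{1-N}\int\phi^{3-N}\Big)^{1/2}\le|E|^2 .
\]
So $D_u'(t)\ge0$, strictly if $E\ne0$ and $u$ is nonconstant.

The continuous function $D$ therefore has nonnegative right Dini derivatives and is nondecreasing. Since $D(t_1)=0$, it vanishes identically. For $t<t_1$ the strict inequality excludes nonconstant minimizers when $E\neq0$. Obata's theorem covers the case $E=0$.
\end{proof}

\section{The isoperimetric mechanism}\label{sec:iso}

Let $X$ have dimension $d\ge2$, and let $\Per(\Omega)$ be the perimeter of $\Omega\subset X$ divided by $\Vol(X)$. Let $I_d(v)$ be this quantity for a cap of measure $v$ in the unit sphere $\Sph^d$. If the cap has radius $\theta$, then $I_d'=(d-1)\cot\theta$ and $I_dI_d''=-(d-1)/\sin^2\theta$. Thus
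\begin{equation}\label{eq:profile}
I_d''<0,\qquad -I_dI_d''-\frac{(I_d')^2}{d-1}=d-1 .
\end{equation}

\begin{defn}[L\'evy--Gromov property]
For $\rho>0$, we say that $X$ satisfies $\LG(\rho)$ if
\[
\Per(\Omega)\ge\sqrt{\rho/(d-1)}\;I_d(\mu(\Omega))\qquad\text{for every }\Omega\text{ of finite perimeter}.
\]
\end{defn}

The L\'evy--Gromov theorem \cite[Appendix C]{Gromov} says that $\Ric\ge\rho$ implies $\LG(\rho)$. For $0\le f\in H^1(X)$, let $f^*$ be the equimeasurable function on $\Sph^d$ that depends only on the polar angle $\theta$ and is nonincreasing. If $X$ satisfies $\LG(d-1)$, then $f^*\in H^1(\Sph^d)$ and
\begin{equation}\label{eq:PS}
\int_{\Sph^d}|\nabla f^*|^2\le\int_X|\nabla f|^2,\qquad
\int_{\Sph^d}\chi(f^*)|\nabla f^*|\le\int_X\chi(f)|\nabla f|
\end{equation}
for every Borel function $\chi\ge0$. The first is the P\'olya--Szeg\H o inequality \cite{BM,Ilias}, and the second is immediate from the coarea formula.

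In the next theorem the extinction time takes the place of the Ricci bound. Isoperimetric comparison under the Ricci flow goes back to Hamilton \cite{Ham} and Andrews and Bryan \cite{AB}, who work on surfaces and forward in time. Here the comparison runs backward in time, and it uses Gromov's proof of the L\'evy--Gromov theorem in infinitesimal form.

\begin{thm}[L\'evy--Gromov inequality from the extinction time]\label{thm:LG}
Let $g(t)$, $0\le t<T<\infty$, be a Ricci flow on $X^d$ such that every $g(t)$ has constant scalar curvature. Suppose that $g(t)\to0$ uniformly as $t\uparrow T$. Then $g(0)$ satisfies $\LG(1/(2T))$.
\end{thm}

\begin{proof}
Fix $0<\ep<\max I_d$ and set
\[
\Gamma(t)=\inf\Big\{\frac{\Per_t(\Omega)}{I_d(\mu(\Omega))-\ep}:\ I_d(\mu(\Omega))>\ep\Big\}.
\]
Since $\mu$ is fixed, $\Per_t(\Omega)=\int|D1_\Omega|_{g(t)}\,d\mu$ depends on $t$ only through the norm on covectors. It follows that $\Gamma$ is locally Lipschitz, that $\Gamma(t)\to\infty$ as $t\uparrow T$, and that
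\begin{equation}\label{eq:perdot}
\frac d{dt}\log\Per_t(\Omega)=\bar\rho,
\end{equation}
where $\bar\rho$ is the average of $\Ric(\nu,\nu)$ over the reduced boundary of $\Omega$.

Fix $t$. Admissible sets have measure bounded away from $0$ and $1$, so their perimeters are bounded below. By compactness in $BV$, the infimum $\Gamma(t)>0$ is attained by some $\Omega$, which is an isoperimetric region. Off a closed set of dimension at most $d-8$, its boundary is a smooth hypersurface $\Sigma$ of constant mean curvature $H$. Moreover, any point of $\partial\Omega$ that is nearest to a point off $\partial\Omega$ lies in $\Sigma$ \cite{Gromov,Morgan}.

Put $v_0=\mu(\Omega)$ and $b=\Gamma(t)(I_d-\ep)$, so that $\Per(\Omega)=b(v_0)$. Let $r$ be the signed distance to $\partial\Omega$, negative inside, and let $V(s)=\mu\{r<s\}$. By the coarea formula, $V'(s)\ge b(V(s))$ for almost every small $s$. Comparing with the solution of $W'=b(W)$, $W(0)=v_0$, we obtain for small $s$ of either sign
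\begin{equation}\label{eq:lower}
\frac{V(s)-v_0}{s\,b(v_0)}\ge1+\frac s2b'+\frac{s^2}6\big((b')^2+bb''\big)-C|s|^3,
\end{equation}
where $b,b',b''$ are evaluated at $v_0$.

Let $j^{d-1}$ be the Jacobian of the normal exponential map of $\Sigma$ along a normal geodesic $\gamma$. Up to the first focal point,
\[
j''\le-\frac{\Ric(\gamma',\gamma')}{d-1}\,j,\qquad j(0)=1,\qquad j'(0)=\frac H{d-1}.
\]
We have $\Ric(\gamma'(s),\gamma'(s))\ge\Ric(\nu,\nu)-C|s|$ uniformly on $\Sigma$. Sturm comparison therefore gives
\[
j^{d-1}\le1+Hs+\frac{s^2}2\Big(\frac{d-2}{d-1}H^2-\Ric(\nu,\nu)\Big)+C|s|^3
\]
for small $s$, again uniformly. Minimizing normal geodesics from $\Sigma$ cover $X\setminus\partial\Omega$. Hence
\begin{equation}\label{eq:upper}
\frac{V(s)-v_0}{s\,b(v_0)}\le1+\frac s2H+\frac{s^2}6\Big(\frac{d-2}{d-1}H^2-\bar\rho\Big)+C|s|^3 .
\end{equation}

Both signs of $s$ are allowed in \eqref{eq:lower} and \eqref{eq:upper}, so $H=b'$. The second-order terms and \eqref{eq:profile} then give
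\[
\bar\rho\le-bb''-\frac{(b')^2}{d-1}=\Gamma^2\big(d-1+\ep I_d''(v_0)\big)\le(d-1)\Gamma^2 .
\]
Use $\Omega$ as a competitor at nearby times. By \eqref{eq:perdot}, $\Gamma'\le(d-1)\Gamma^3$ wherever $\Gamma$ is differentiable. So $\Gamma^{-2}+2(d-1)t$ is nondecreasing, and letting $t\uparrow T$ yields $\Gamma(0)^{-2}\le2(d-1)T$. Finally let $\ep\downarrow0$.
\end{proof}

Equality holds for the shrinking round sphere. We need the following consequence.

\begin{cor}\label{cor:LG}
In Theorem~\ref{thm:LG}, suppose that $g(0)$ has positive scalar curvature. Then every $g(t)$ satisfies $\LG(R(t)/d)$. If $d\ge3$, every $g(t)$ is Yamabe.
\end{cor}

\begin{proof}
By \eqref{eq:Rdot}, $T-t\le d/(2R(t))$. This gives the first claim. For the second, scale so that $R=d(d-1)$. Then \eqref{eq:PS} and the sharp Sobolev inequality on the sphere give $Q_g(u)\ge Q_{\Sph^d}(|u|^*)\ge d(d-1)$.
\end{proof}

\section{A sharp Sobolev inequality on fibrations}\label{sec:sob}

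Throughout this section $m,n\ge2$ and
\[
N=m+n,\qquad p=\frac{2N}{N-2},\qquad q=\frac{2(N-1)}{N-2},\qquad a=1+\frac{2(n-1)}m .
\]
We shall describe a function on each fiber by two numbers, its $L^q$ norm and a concentration ratio. A Gagliardo--Nirenberg inequality bounds the energy in the fiber in terms of these numbers. What remains is a variational problem for two functions on the base.

Both steps reduce to ordinary differential equations on a sphere $\Sph^d$. For a vector field $\xi(\theta)\partial_\theta$, we write
\[
P=\frac{\xi'+(d-1)\xi\cot\theta}d,\qquad \delta=\xi'-\xi\cot\theta .
\]
Thus the divergence is $d\cdot P$, and
\begin{equation}\label{eq:zonal}
\xi'=P+\frac{d-1}d\,\delta,\qquad \xi\cot\theta=P-\frac\delta d,\qquad \delta'+d\,\delta\cot\theta=d\,(P'+\xi).
\end{equation}

We begin with the fiber. The exponents below are those of Del Pino and Dolbeault \cite{DD}, and the quotient is Case's weighted Yamabe quotient \cite{Case}. The analogous inequality with $n=1$ was proved by Wang and Zhang \cite{WZ}, by a different method.

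\begin{prop}[Fiber inequality]\label{prop:fiber}
Let $F^m$ satisfy $\LG(\rho)$, and put $c=m\rho/(N-1)$. Every nonzero $u\ge0$ in $H^1(F)$ satisfies
\begin{equation}\label{eq:GN}
\mathcal E(u):=\int_F\Big(\frac4{N-2}|\nabla u|^2+cu^2\Big)\ge c\,\|u\|_q^2\Big(\frac{\|u\|_p}{\|u\|_q}\Big)^{pa}.
\end{equation}
\end{prop}

\begin{proof}
By scaling and \eqref{eq:PS}, we may take $F=\Sph^m$ and $\rho=m-1$. It suffices to prove \eqref{eq:GN} with $a$ replaced by an arbitrary $b\in(0,a)$.

We minimize $\mathcal E(u)/\|u\|_p^{pb}$ subject to $\|u\|_q=1$. The usual Gagliardo--Nirenberg inequality gives $\|u\|_p^{pa}\le C\mathcal E(u)$, so minimizing sequences are bounded in $H^1$. The exponent $p$ is subcritical in dimension $m$. Hence there is a minimizer $u$, and we may assume $u=u^*$. It solves
\[
-\frac4{N-2}\Delta u+cu=\alpha u^{p-1}-\beta u^{q-1},\qquad \beta=\Big(\frac{pb}2-1\Big)\mathcal E(u),
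\]
for some constant $\alpha$, and it is smooth and positive. We must show that $u$ is constant. Suppose it is not.

Write $u=\phi^{-(N-2)/2}$ and $\xi=\phi'\ge0$. By uniqueness for the differential equation, $\xi$ does not vanish identically on any interval. The equation becomes
\[
2m\phi P-N\xi^2+c\phi^2+\beta\phi=\alpha .
\]
Set $\tau=N(m-1)/m$ and $U=nP+\frac{mn}{N-1}\phi-\frac\beta2$. Differentiating and using \eqref{eq:zonal} with $d=m$, we get
\begin{equation}\label{eq:system}
\delta'+m\delta\cot\theta=\frac\xi\phi(U+\tau\delta),\qquad
U'=\frac nm\frac\xi\phi(U+\tau\delta)-\frac{n(n-1)}{N-1}\xi .
\end{equation}

\emph{Step 1: $\delta\ge0$ and $U(\pi)\le0$.} The function $Z=\phi^{-\tau}\delta\sin^m\theta$ vanishes at $0$ and $\pi$. By \eqref{eq:system},
\[
Z'=\phi^{-\tau-1}\xi\,U\sin^m\theta,\qquad
(\phi^{-n/m}U)'=\phi^{-n/m}\xi\Big(\frac{n\tau}m\frac\delta\phi-\frac{n(n-1)}{N-1}\Big).
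\]
On a component of $\{Z<0\}$, the function $\phi^{-n/m}U$ is nonincreasing. So on that interval $Z$ is first nondecreasing and then nonincreasing. It vanishes at both ends, so it cannot be negative in between. Thus $Z\ge0$. If $U(\pi)>0$, then $Z$ would increase strictly to $Z(\pi)=0$ near $\pi$, which is impossible.

\emph{Step 2: a Pohozaev inequality.} Put
\[
S=U-\frac{n(n-1)}{(N-1)(N-2)}\phi=nP+\frac{n(m-1)}{N-2}\phi-\frac\beta2,\qquad G=\phi^{1-N}(S+\tau\delta).
\]
Since $\tau+n/m=N-1$, the system \eqref{eq:system} gives $G'=-m\tau\phi^{1-N}\delta\cot\theta$. Also $\delta(\pi)=0$, so $G(\pi)\le0$ by Step 1. Let $V(\theta)=\int_0^\theta\sin^{m-1}s\,ds$. Integration by parts yields
\[
\int_0^\pi\phi^{1-N}S\sin^{m-1}\theta\,d\theta
=V(\pi)G(\pi)-\tau\int_0^\pi\phi^{1-N}\delta\,\frac{\sin^m\theta-mV\cos\theta}{\sin\theta}\,d\theta .
\]
The last numerator vanishes at $0$ and has derivative $mV\sin\theta\ge0$. We conclude that $\int_{\Sph^m}\phi^{1-N}S\le0$.

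On the other hand, $\int\phi^{1-N}=\|u\|_q^q=1$, and
\[
\int\phi^{1-N}P=\frac{N-1}m\int\phi^{-N}\xi^2,\qquad
\mathcal E(u)=\int\big((N-2)\phi^{-N}\xi^2+c\phi^{2-N}\big).
\]
Therefore
\[
\int_{\Sph^m}\phi^{1-N}S=\frac{n(N-1)}{m(N-2)}\mathcal E(u)-\frac\beta2=\frac p4(a-b)\,\mathcal E(u)>0,
\]
a contradiction.
\end{proof}

We turn to the base. The cost of concentration in the fibers will be measured by the strictly convex function
\begin{equation}
\Psi(J)=\frac{mJ^a+(n-1)J^{-1}}{N-1},\qquad J\ge1 .
\end{equation}

\begin{prop}[Base inequality]\label{prop:base}
Let $B^n$ satisfy $\LG(n-1)$. Let $0\le f\in H^1(B)$, and let $J\ge1$ be bounded and measurable, with $\int Jf^p=1$. Then
\begin{equation}\label{eq:base}
\mathcal G(f,J):=\int_B\Big(\frac4{N-2}\frac{|\nabla f|^2}J+n\Psi(J)f^2\Big)\ge n,
\end{equation}
with equality only if $f=J=1$.
\end{prop}

\begin{proof}
Fix $K>1$ with $J\le K$. We work among pairs that obey this bound.

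\emph{Step 1: symmetrization.} Write the conditional expectation of $J$ given $f$ as $j(f)$, and put $J^*=j(f^*)$ on $\Sph^n$. The constraint is preserved. By Jensen's inequality, the second term of $\mathcal G$ does not increase. Since $f^*$ is monotone in $\theta$, there is a Borel function $\chi\ge0$ with $|\nabla f^*|=\chi(f^*)J^*$ almost everywhere. By \eqref{eq:PS},
\[
\int\frac{|\nabla f|^2}J\ge\int\big(2\chi(f)|\nabla f|-\chi(f)^2J\big)
\ge\int\big(2\chi(f^*)|\nabla f^*|-\chi(f^*)^2J^*\big)=\int\frac{|\nabla f^*|^2}{J^*}.
\]
So $\mathcal G(f^*,J^*)\le\mathcal G(f,J)$. Moreover, $f^*=J^*=1$ forces $f=J=1$.

On $\Sph^n$ the infimum $\Lambda$ of $\mathcal G$ is attained. Indeed, along a subsequence of a minimizing sequence, $f_i$ converges weakly in $H^1$ and strongly in $L^p$, while $J_i$ converges weak-$*$ in $L^\infty$. The constraint passes to the limit. The functional is lower semicontinuous because $\Psi$ and $(w,J)\mapsto|w|^2/J$ are convex. It remains to show that a minimizer on $\Sph^n$ that depends only on $\theta$, with $f$ nonincreasing, is $f=J=1$.

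\emph{Step 2: the Euler--Lagrange conditions.} Varying $f$ gives
\begin{equation}\label{eq:ELf}
-\frac4{N-2}\dv\frac{\nabla f}J+n\Psi(J)f=\Lambda Jf^{p-1}.
\end{equation}
This equation is uniformly elliptic and subcritical, so $f$ is continuous and positive. Put
\[
f=\phi^{-(N-2)/2},\qquad \xi=\frac{\phi'}J\ge0,\qquad \sigma=\frac\phi J,\qquad z=J^{a+1}-1\ge0 .
\]
Integrating \eqref{eq:ELf} from either pole shows that $\xi$ is Lipschitz on $[0,\pi]$ and is $O(\sin\theta)$. Define $P$ and $\delta$ with $d=n$. Then \eqref{eq:ELf} reads
\begin{equation}\label{eq:EL1}
2n\sigma P+nJ\Psi(J)\sigma^2=\Lambda+N\xi^2 .
\end{equation}
Varying $J$ shows that
\begin{equation}\label{eq:EL2}
\frac{Nn}{N-2}\Psi'(J)\phi^2-\Lambda-N\xi^2\quad\text{is $\ge0$ where $J<K$ and $\le0$ where $J>1$.}
\end{equation}
Since $\Psi''>0$, this determines $J$ as a locally Lipschitz function of $(\phi,\xi)$. Hence $J$ and $P$ are Lipschitz on $[0,\pi]$, and $\delta$ is bounded and locally Lipschitz on $(0,\pi)$.

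We have $m(a+1)=2(N-1)$ and
\[
J\Psi=1+\frac{mz}{N-1},\qquad J^2\Psi'=1+\frac{maz}{N-1},\qquad J^3\Psi''=\frac{2(n-1)}{N-1}(a+1+az).
\]
In view of \eqref{eq:EL1}, condition \eqref{eq:EL2} is therefore equivalent to
\begin{equation}\label{eq:EL3}
P\le\frac{(1+nz)\sigma}{N-2}\ \text{ where }J<K,\qquad P\ge\frac{(1+nz)\sigma}{N-2}\ \text{ where }J>1 .
\end{equation}

\emph{Step 3: $\delta\ge0$ on $(0,\pi/2]$.} Let $\ell=J'/J$, so that $\sigma'=\xi-\sigma\ell$ and $(J\Psi)'=2(1+z)\ell$. Differentiate \eqref{eq:EL1} and use \eqref{eq:zonal}. Almost everywhere,
\begin{equation}\label{eq:delta}
\delta'+n\delta\cot\theta=\frac\xi\sigma\Big(\frac{N(n-1)}n\delta+mP-\frac{mnz\sigma}{N-1}\Big)+n\ell\Big(P-\frac{(n-1)z\sigma}{N-1}\Big).
\end{equation}
We claim that on $(0,\pi/2)$ the right-hand side is a bounded multiple of $\delta$ plus a nonnegative term. There are three cases.

On $\{J=1\}$ we have $\ell=z=0$ almost everywhere, and \eqref{eq:delta} becomes
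\begin{equation}\label{eq:delta1}
\delta'+n\delta\cot\theta=\frac\xi\phi\big((N-1)\delta+m\xi\cot\theta\big).
\end{equation}
On $\{J=K\}$ we have $\ell=0$ almost everywhere, and $P\ge nz\sigma/(N-1)$ by \eqref{eq:EL3}. On $\{1<J<K\}$, equality holds in \eqref{eq:EL2} and \eqref{eq:EL3}. Differentiating \eqref{eq:EL2} there gives
\[
n\ell=\frac{\xi}{(a+1+az)\sigma}\Big(\frac{(N-1)(N-2)}n\frac\delta\sigma-(N-1+nz)\Big).
\]
After this is substituted in \eqref{eq:delta}, the terms without $\delta$ add up to
\[
\xi\,\frac{N-1+nz}{(N-1)(N-2)}\Big(m-\frac{N-1+maz}{a+1+az}\Big)=\frac{\xi\,(N-1+nz)}{(N-2)(a+1+az)}\ge0 .
\]
This proves the claim. Since $\delta\sin^n\theta\to0$ as $\theta\downarrow0$, Gronwall's inequality gives $\delta\ge0$ on $(0,\pi/2]$.

\emph{Step 4: $J\equiv1$.} Suppose not. By \eqref{eq:EL3}, $P>\sigma/(N-2)$ wherever $J>1$. On the other hand $P(\pi)\le0$, because $\xi\ge0=\xi(\pi)$. Let $\theta_1\in(0,\pi)$ be the last point at which $P=\sigma/(N-2)$. Then $J=1$ on $[\theta_1,\pi]$.

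On this interval put $v=\phi^{-N/2}\xi$, a positive constant multiple of $-f'$. From \eqref{eq:EL1} and \eqref{eq:delta1},
\[
\Big(\phi^{1-N}\Big(\frac\phi{N-2}-P\Big)\Big)'=\frac{N(n-1)}n\,v^2\cot\theta,\qquad
\big(\phi^{1-N}\delta\sin^n\theta\big)'=m\,v^2\cot\theta\sin^n\theta .
\]
Integrating the first identity gives the first inequality in
\begin{equation}\label{eq:two}
\int_{\theta_1}^\pi v^2\cot\theta\,d\theta>0,\qquad \int_{\theta_1}^\pi v^2\cot\theta\sin^n\theta\,d\theta\le0 .
\end{equation}
In particular $\theta_1<\pi/2$. So $\delta(\theta_1)\ge0$ by Step 3, and the second identity gives the second inequality.

We show that the two inequalities are incompatible. Differentiating \eqref{eq:ELf} gives
\[
v''+(n-1)v'\cot\theta+\Big(\omega-\frac{n-1}{\sin^2\theta}\Big)v=0,\qquad \omega=\frac{N-2}4\big((p-1)\Lambda f^{p-2}-n\big),
\]
where $\omega$ is nonincreasing. The solution $v$ is nonnegative and nontrivial, so it is positive on $(\theta_1,\pi)$. Let $\tilde v(\theta)=v(\pi-\theta)$. On $(\theta_1,\pi/2]$,
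\[
\big((v'\tilde v-v\tilde v')\sin^{n-1}\theta\big)'=\big(\omega(\pi-\theta)-\omega(\theta)\big)v\tilde v\sin^{n-1}\theta\le0 .
\]
Thus $v/\tilde v$ is first nondecreasing and then nonincreasing, and it equals $1$ at $\pi/2$. It follows that, for some $\theta_*\in[\theta_1,\pi/2]$, the function
\[
\eta=\big(v^2\,1_{\{\theta>\theta_1\}}-\tilde v^2\big)\cot\theta
\]
is nonpositive on $(0,\theta_*)$ and nonnegative on $(\theta_*,\pi/2)$. Consequently
\[
\int_{\theta_1}^\pi v^2\cot\theta\sin^n\theta\,d\theta=\int_0^{\pi/2}\eta\sin^n\theta\,d\theta
\ge\sin^n\theta_*\int_0^{\pi/2}\eta\,d\theta=\sin^n\theta_*\int_{\theta_1}^\pi v^2\cot\theta\,d\theta .
\]
This contradicts \eqref{eq:two}.

\emph{Step 5: $f\equiv1$.} With $J=1$, the statement is the subcritical Sobolev inequality of \cite{BVV,Beckner}. The following argument includes the equality case. Let $\kappa=m/(n+2)$. Equation \eqref{eq:delta1} now holds on $(0,\pi)$ and gives
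\[
\Big(\phi^{1+2\kappa-N}\Big(\delta-\kappa\frac{\xi^2}\phi\Big)\sin^n\theta\Big)'=\kappa(N-2\kappa)\,\phi^{2\kappa-1-N}\xi^3\sin^n\theta .
\]
Integrate over $(0,\pi)$. Since $\xi\ge0$ and $N>2\kappa$, we get $\xi\equiv0$.
\end{proof}

\begin{thm}[Sobolev inequality on a fibration]\label{thm:sobolev}
Let $F^m\to M\to B^n$ be a Riemannian submersion with totally geodesic fibers, where $m,n\ge2$. If $B$ satisfies $\LG(n-1)$ and $F$ satisfies $\LG(n)$, then
\begin{equation}\label{eq:sobolev}
\int_M\Big(\frac4{N-2}|\nabla u|^2+nu^2\Big)\ge n\|u\|_p^2\qquad\text{for all }u\in H^1(M).
\end{equation}
Equality holds only for constants.
\end{thm}

\begin{proof}
By approximation, it suffices to prove \eqref{eq:sobolev} for smooth $u>0$. For $y\in B$ define
\[
f(y)=\|u\|_{L^q(F_y)},\qquad J(y)=f(y)^{-p}\int_{F_y}u^p\ge1 .
\]
Horizontal transport is an isometry between fibers \cite[Chapter 9]{Besse}. Hence $\int_Mu^p=\int_BJf^p$, and $f^{q-1}Xf=\int_{F_y}u^{q-1}\tilde Xu$ for every $X\in T_yB$ with horizontal lift $\tilde X$. Since $2(q-1)=p$, the Cauchy--Schwarz inequality gives
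\[
\int_{F_y}|\nabla^{\mathrm{hor}}u|^2\ge\frac{|\nabla f|^2}J,\qquad \int_{F_y}u^2\ge\frac{f^2}J .
\]
Split $n=\frac{mn}{N-1}+\frac{n(n-1)}{N-1}$. Proposition~\ref{prop:fiber} with $\rho=n$, together with the second inequality above, gives
\[
\int_{F_y}\Big(\frac4{N-2}|\nabla^{\mathrm{vert}}u|^2+nu^2\Big)\ge n\Psi(J)f^2 .
\]
So the left-hand side of \eqref{eq:sobolev} is at least $\mathcal G(f,J)$, and Proposition~\ref{prop:base} proves the inequality.

If $u\ne0$ attains equality, then $|u|$ is smooth and positive by elliptic regularity \cite{LP}. The argument above applies to it and shows that $f$ is constant and $J=1$. Equality in H\"older's inequality then makes $|u|$ constant on each fiber, so $u$ is constant.
\end{proof}

\section{Hopf fibrations and the continuous regime}\label{sec:hopf}

Let $R_F$ and $R_B$ be the scalar curvatures of the fiber and the base. O'Neill's formulas \cite[Chapter 9]{Besse}, \cite{Ziller} give the following values for the metrics in \eqref{eq:list}:
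\begin{equation}\label{eq:scal}
\begin{aligned}
\mathrm{(A)}\quad&R=\frac{4k(k+1)}h-\frac{2kx}{h^2},&
\mathrm{(B)}\quad&R=R_F+\frac{16k(k+2)}h-\frac{4k(x_1+x_2+x_3)}{h^2},\\
\mathrm{(C)}\quad&R=\frac8x+\frac{16k(k+2)}h-\frac{8kx}{h^2},\quad&
\mathrm{(D)}\quad&R=\frac{42}x+\frac{224}h-\frac{56x}{h^2}.
\end{aligned}
\end{equation}
In each case the term in $1/h$ is $R_B$, and $R\le R_F+R_B$. In case (B),
\begin{equation}\label{eq:RF}
R_F=\frac{8x_1x_2-2(x_3-x_1-x_2)^2}{x_1x_2x_3}\le\frac8{x_3}.
\end{equation}

The Ricci flow preserves each family and is an ordinary differential equation on it. If $R>0$ initially, its maximal existence time $T$ is finite by \eqref{eq:Rdot}. Moreover,
\begin{equation}\label{eq:blow}
R(t)\to\infty\qquad\text{as }t\uparrow T,
\end{equation}
as is true of homogeneous flows in general \cite{Lafuente}. Indeed, otherwise $\int_0^T|\Ric|^2\,dt$ would be finite, the metrics would stay in a compact subset of the family, and the flow would continue past $T$.

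\begin{lemma}\label{lem:S3}
In case \textup{(A)}, and in case \textup{(B)} with $k=0$, the Ricci flow of a metric with $R>0$ satisfies $g(t)\to0$. In particular, a left-invariant metric on $\Sph^3$ with $R>0$ satisfies $\LG(R/3)$.
\end{lemma}

\begin{proof}
In case (A), \eqref{eq:scal} and \eqref{eq:blow} give $h\to0$ and $x<2(k+1)h$. On $\Sph^3$, \eqref{eq:RF} and \eqref{eq:blow} give $x_3\to0$. Now apply Corollary~\ref{cor:LG}.
\end{proof}

\begin{prop}[Minimality criterion]\label{prop:criterion}
In cases \textup{(B)} and \textup{(C)} with $k\ge1$, and in case \textup{(D)}, every invariant metric with
\begin{equation}\label{eq:criterion}
\frac R{N-1}\le\frac{R_B}{n-1}
\end{equation}
is Yamabe. The constants are its only minimizers if it is not round, and also if equality holds in \eqref{eq:criterion}.
\end{prop}

\begin{proof}
If $R\le0$, the assertion follows from H\"older's inequality. Assume $R>0$.

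Suppose first that equality holds in \eqref{eq:criterion}. Scale so that $\Ric_B=n-1$. Then $B$ satisfies $\LG(n-1)$, and
\[
R=n(N-1),\qquad R_F\ge R-R_B=mn .
\]
The fiber is a round sphere or a left-invariant $\Sph^3$, so it satisfies $\LG(n)$, in the second case by Lemma~\ref{lem:S3}. Multiplying \eqref{eq:sobolev} by $N-1$ gives $Q_g\ge R$, with equality only for constants.

Suppose next that \eqref{eq:criterion} is strict, and run the Ricci flow. If equality is reached at some time, the previous case and Lemma~\ref{lem:back} finish the proof. Otherwise $hR$ stays bounded, so $h\to0$ by \eqref{eq:blow}. Let $x$ denote the largest vertical eigenvalue. By \eqref{eq:scal} and \eqref{eq:RF},
\[
0<hR\le C_1\frac hx+C_2-C_3\frac xh
\]
for positive constants $C_i$. Thus $x/h$ is bounded and $g(t)\to0$. By Corollary~\ref{cor:LG} every $g(t)$ is Yamabe, and Lemma~\ref{lem:back} gives the uniqueness statement.
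\end{proof}

The right-hand side of \eqref{eq:criterion} is the Lichnerowicz lower bound for $\lambda_1(B)$. The criterion therefore reaches the stability threshold when the base is a round sphere.

\section{The cubic obstruction}\label{sec:cubic}

We now consider the canonical variation in case (B) or (C), with $k\ge2$. Here $n=4k$ and $\lambda_1(B)=8(k+1)$. By \eqref{eq:scal}, $R(g_x)$ decreases strictly from $+\infty$ to $-\infty$. In this section we take \eqref{eq:x0} as the definition of $x_\#$ and $x_0$. Then \eqref{eq:criterion} holds exactly for $x\ge x_0$, and $x_\#<x_0$ because $k\ge2$.

The third variation of the Yamabe functional was computed by Kobayashi \cite{Kob92}. Carlotto, Chodosh and Rubinstein used its nonvanishing on products with a complex projective factor \cite{CCR}. The same effect occurs here.

\begin{lemma}[Cubic obstruction]\label{lem:cubic}
The metric $g_{x_\#}$ is not Yamabe.
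\end{lemma}

\begin{proof}
For $(w_0,\dots,w_k)\in\Sph^{4k+3}\subset\mathbb H^{k+1}$, let $\psi=|w_0|^2-1/(k+1)$. This spherical harmonic of degree two descends to $\HP^k$. Its lift to $(M,g_x)$ is an eigenfunction with eigenvalue $8(k+1)$. The variable $|w_0|^2$ has the beta distribution with parameters $2$ and $2k$, so
\[
\int\psi^3=\frac{k(k-1)}{(k+1)^3(k+2)(2k+3)}>0 .
\]
At $x_\#$ the quadratic term in \eqref{eq:taylor} vanishes. Hence $Q(1+\ep\psi)<R$ for small $\ep>0$.
\end{proof}

\begin{lemma}[A single threshold]\label{lem:single}
Let $x\le x_0$.
\begin{enumerate}
\item[(i)] The metric $g_x$ is unstable if $x<x_\#$, stable if $x=x_\#$, and strictly stable if $x>x_\#$.
\item[(ii)] The metric $g_x$ is not Einstein. If $g_{x'}$ is Yamabe for some $x'<x$, then so is $g_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\le x_0$ we have $R\le R_F+R_B\le R_F+\frac{n-1}{N-1}R$. Therefore
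\begin{equation}\label{eq:chain}
\frac{R_B}n<\frac R{N-1}\le\frac{R_F}m<\frac{R_F}{m-1}=\lambda_1(F).
\end{equation}
Splitting a function into its fiber average and the remainder shows that
\[
\min\{\lambda_1(B),\lambda_1(F)\}\le\lambda_1(g_x)\le\lambda_1(B).
\]
Together with \eqref{eq:chain}, this proves (i).

The Ricci tensor of $g_x$ has a vertical eigenvalue $r_V(x)\ge R_F/m$ and a horizontal eigenvalue $r_H(x)\le R_B/n$ \cite[9.70]{Besse}. By \eqref{eq:chain}, $r_V>r_H$ on $(0,x_0]$. The Ricci flow has the form $h(t)g_{x(t)}$. In the time variable $s$ defined by $ds=dt/h$, it reads
\[
\frac{d\log x}{ds}=-2\big(r_V(x)-r_H(x)\big),\qquad \frac{d\log h}{ds}=-2r_H(x).
\]
So the flow from $g_x$ reaches a multiple of $g_{x'}$ before it becomes singular. Lemma~\ref{lem:back} gives (ii).
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
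For (1), the base is the round sphere of radius $1/2$, so $\lambda_1(B)=R_B/(n-1)=4n$. A Yamabe metric is stable by \eqref{eq:taylor}. A stable metric satisfies $R/(N-1)\le\lambda_1(g)\le4n$. This last inequality is \eqref{eq:criterion}, which implies that $g$ is Yamabe. This proves \eqref{eq:main}, and Proposition~\ref{prop:criterion} also gives uniqueness.

At $x_c=x_\#$, equality holds in \eqref{eq:criterion}, so the constants are the only minimizers. In particular $g_{x_c}$ is not conformal to the round sphere. Lemma~\ref{lem:compact} shows that the transition is continuous.

For (2), define $x_\#$ and $x_0$ by \eqref{eq:x0}. Proposition~\ref{prop:criterion} shows that $g_x$ is Yamabe, hence stable, for $x\ge x_0$. By Lemma~\ref{lem:single}(i), the stable range is exactly $[x_\#,\infty)$. The set of $x$ for which $g_x$ is Yamabe is closed, and by Lemma~\ref{lem:single}(ii) it is an interval $[x_c,\infty)$. Lemma~\ref{lem:cubic} gives $x_\#<x_c\le x_0$.

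By Lemma~\ref{lem:single}, $g_{x_c}$ is strictly stable and not Einstein. It is therefore not conformal to the round sphere. Apply Lemma~\ref{lem:compact} along a sequence $x_i\uparrow x_c$. A subsequence of the minimizers converges to a nonconstant minimizer of $Q_{g_{x_c}}$, so the transition is discontinuous. At $x_0$ only the constants minimize, and hence $x_c<x_0$.

For (3), the case $R\le0$ follows from H\"older's inequality. If $R>0$, then Lemma~\ref{lem:S3} and Corollary~\ref{cor:LG} show that the whole Ricci flow consists of Yamabe metrics. Uniqueness follows from Lemma~\ref{lem:back}.
\end{proof}

\end{document}
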